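\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\G}{\mathcal G}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\Typ}{\operatorname{Typ}}
\newcommand{\SL}{\operatorname{SL}}

\begin{document}
\title[Type semigroups and assembly maps]{Ghost projections, type semigroups and the injectivity of assembly maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 46L80, Secondary 19K56, 20F06, 22A22, 37B05}
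\keywords{Ample groupoid, Type semigroup, Baum--Connes conjecture, Coarse Novikov conjecture.}

\begin{abstract}
We construct a free minimal action of a finitely generated torsion-free group on the Cantor set whose groupoid $\G$ has an element of infinite order in the kernel of the canonical map $H_0(\G)\to K_0(C^*_r(\G))$. In particular, the type semigroup of $\G$ does not embed in the Murray--von Neumann semigroup of $C^*_r(\G)$. It follows that the Baum--Connes assembly map of a discrete group with commutative coefficients need not be rationally injective. The same mechanism produces a connected graph of bounded valence whose coarse assembly map is not rationally injective, so the coarse Novikov conjecture is false.
\end{abstract}

\maketitle

\section*{Introduction.}

Two compact open sets of units of an ample groupoid $\G$ can be compared by cutting and translating, or by partial isometries in the reduced $C^*$-algebra. The first comparison is recorded by the type semigroup $\Typ(\G)$, and the second by the Murray--von Neumann semigroup $\mathcal V(C^*_r(\G))$. There are canonical maps
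\[
\Typ(\G)\longrightarrow \mathcal V(C^*_r(\G)),\qquad
\mu_0\colon H_0(\G)\longrightarrow K_0(C^*_r(\G)),
\]
the second being induced by the first on enveloping groups. In \cite{ABPS}, Ara, Bosa, Pardo and Sims realized all finitely generated conical refinement monoids as type semigroups of amenable groupoids, and asked for which ample groupoids these two maps are injective. Injectivity is what allows an invariant computed in the groupoid to be recovered from its $C^*$-algebra.

The map $\mu_0$ is the degree zero part of the comparison between homology and $K$-theory initiated by Matui \cite{Matui12}; see also \cite{PY, Matui26}. B\"onicke, Dell'Aiera, Gabe and Willett proved that it is injective for second countable principal groupoids of dynamic asymptotic dimension at most two, and gave an example where it is not surjective \cite[Theorems D and F]{BDGW}. It is natural to expect that $\mu_0$ is always injective modulo torsion, since this is the lowest degree case of a Novikov-type conjecture.

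We show that this is false, even for free minimal actions. Our main result is Theorem~\ref{thm:main}: there are a free minimal action of a finitely generated torsion-free group $\Gamma$ on the Cantor set $\Omega$ and a clopen set $U\subseteq\Omega$ such that
\begin{itemize}
\item $1$ and $1-1_U$ are equivalent projections in $C(\Omega)\rtimes_r\Gamma$, and
\item the class of $1_U$ has infinite order in $H_0(\Omega\rtimes\Gamma)$.
\end{itemize}

The construction also answers two questions about assembly maps. Higson, Lafforgue and Skandalis \cite{HLS} showed that the Baum--Connes map can fail to be injective or surjective for Hausdorff groupoids. For discrete groups with coefficients, and for metric spaces of bounded geometry, their examples concern surjectivity. In these two settings injectivity holds in the presence of a coarse embedding into Hilbert space \cite{Yu00, STY}, and it also holds in the examples that Willett and Yu obtained from expanders of large girth \cite{WY}. We prove that the assembly map of $\Gamma$ with coefficients in $C(\Omega)$ is not rationally injective, so that $\Gamma$ has no $\gamma$-element (Theorem~\ref{thm:BC}). We also exhibit a connected graph of bounded valence whose coarse assembly map is not rationally injective (Theorem~\ref{thm:coarse}). This disproves the coarse Novikov conjecture. Counterexamples without bounded geometry are in \cite{Yu98, DFW}; we are not aware of earlier counterexamples in either of our two settings.

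The idea is as follows. Stack a sequence of expanders of exponentially growing size on top of a single vertex, and join a fixed proportion of each to the next. As in \cite{HLS}, the spectral gap puts the projection onto the functions that are constant on each level, a \emph{ghost projection}, in the $C^*$-algebra. Compressing the edges between levels by this projection gives a unilateral shift, whose defect is the bottom vertex. So that vertex vanishes in $K_0$. (Kitsios, Schick and Vigolo \cite{KSV} used ghost projections on warped cones to obtain a failure of surjectivity in odd degree.) For the vertex to vanish in $H_0$, there would have to be a locally defined integer flow from it to infinity. We arrange that the flux of any such flow is divisible by every power of $2$. To pass from a graph to a group we use graphical small cancellation, following Gromov \cite{Gromov} and Osajda \cite{Osajda}. The labelling has to distinguish all long paths while repeating every short pattern a highly divisible number of times, and we achieve this with a random linear code.

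The paper is organized as follows. Section~\ref{s:prelim} collects the results that we use. In Section~\ref{s:tower} we build the tower of expanders, and in Section~\ref{s:label} we label it. Section~\ref{s:K} introduces the associated subshift and proves the relation in its crossed product. Section~\ref{s:H} shows that no multiple of this relation holds in homology. In Section~\ref{s:minimal} we make the action free and minimal. The applications to assembly maps are in Section~\ref{s:assembly}.

\section{Preliminaries.}\label{s:prelim}

\subsection{Type semigroups and charges}
Let a countable group $\Lambda$ act on a compact metrizable zero-dimensional space $X$, and let $\G=X\rtimes\Lambda$. The \emph{type semigroup} $\Typ(\G)$ is the commutative monoid generated by symbols $[U]$, for $U\subseteq X$ clopen, subject to
\[
[\emptyset]=0,\qquad [U\sqcup V]=[U]+[V],\qquad [gU]=[U]\quad(g\in\Lambda).
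\]
Its enveloping group is
\[
H_0(\G)=C(X,\Z)/\langle f-g\cdot f: f\in C(X,\Z),\ g\in\Lambda\rangle ,
\]
where it is enough to let $g$ run over a generating set. The two maps in the Introduction send $[U]$ to the class of $1_U\in C^*_r(\G)=C(X)\rtimes_r\Lambda$.

A \emph{charge} on $X$ is a finitely additive function from the clopen sets to $\Q$, with no positivity or boundedness assumed. Invariant charges are the same as homomorphisms $H_0(\G)\to\Q$. Hence $[1_U]$ has infinite order in $H_0(\G)$ if and only if $\nu(U)\neq0$ for some invariant charge $\nu$.

\subsection{Labelled graphs}
In a graph labelled by a finite set $\mathcal S$, each edge is oriented and carries an element of $\mathcal S$. A path may traverse an edge backwards, and it then reads the inverse symbol. A path is \emph{reduced} if it does not backtrack, and a \emph{cycle} is a nontrivial reduced simple closed path. The labelling is \emph{reduced} if each vertex has at most one outgoing and at most one incoming edge with a given label. In that case reduced paths read reduced words, and a path is determined by its word together with its $i$-th vertex, for any $i$.

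A \emph{piece} is a reduced path whose word is also read by a different path. A reduced labelling satisfies $C'(1/6)$ if every piece contained in a cycle has length less than one sixth of the length of that cycle. The graph in the following theorem may be infinite.

\begin{theorem}[{\cite[Theorem 2.18]{Gruber}, \cite[Lemma 2.15]{GS}}]\label{thm:sc}
Let $E$ be a connected graph with a $C'(1/6)$ labelling by $\mathcal S$, and let $\Lambda$ be the group generated by $\mathcal S$ with the words read on closed paths of $E$ as relators.
\begin{enumerate}
\item The group $\Lambda$ has an aspherical presentation. In particular it is torsion-free, of cohomological dimension at most $2$.
\item Every label-preserving map from $E$ to the Cayley graph of $(\Lambda,\mathcal S)$ is an isometric embedding.
\end{enumerate}
\end{theorem}

\subsection{Expanders and the local lemma}
The matrices $\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\2&1\end{smallmatrix}\right)$ freely generate a subgroup of $\SL_2(\Z)$. The kernel of its natural map onto $(\Z/2)^2$ is free of rank five, and has a Schreier basis containing their squares. We fix such a basis
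\[
a=\begin{pmatrix}1&4\\0&1\end{pmatrix},\quad b=\begin{pmatrix}1&0\\4&1\end{pmatrix},\quad c,\quad s,\quad h .
\]
Put $Y_n=\SL_2(\Z/3^n)$ for $n\ge 1$. Then $|Y_n|\le 27^n$ and $|Y_{n+1}|=27|Y_n|$.

\begin{lemma}\label{lem:arith}
There are constants $\eta>0$ and $0<\beta\le 1/2$ such that the following hold for all $n\geq 1$.
\begin{enumerate}
\item If $f\in\ell^2(Y_n)$ has sum zero, then
\[
\sum_{u\in\{a,b\}}\sum_{y\in Y_n}|f(yu)-f(y)|^2\ge\eta\|f\|^2 .
\]
\item A nonempty reduced word in $a,b,c,s,h$ that is the identity modulo $3^n$ has length at least $2\beta n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $4$ is invertible modulo $3^n$, the matrices $a,b$ generate $Y_n$. They generate a Zariski dense subgroup of $\SL_2(\Z)$. Bourgain and Varj\'u \cite[Theorem 1]{BV} proved that the congruence quotients of such a subgroup, with a fixed finite generating set, form a family of expanders. This is (1).

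Part (2) is the argument of \cite{Margulis}. There is $M\ge2$ such that the entries of a word of length $L$ have absolute value at most $M^L$. A nonempty reduced word is not the identity matrix. If it is the identity modulo $3^n$, then $M^L\ge 3^n-1\ge 2^n$.
\end{proof}

We use the Lov\'asz local lemma in the following form.

\begin{lemma}\label{lem:LLL}
Consider finitely many independent random variables and finitely many events, each event $A$ being determined by a nonempty set $v(A)$ of the variables. Suppose that, for every variable $z$,
\[
\sum_{A\,:\,z\in v(A)}2^{|v(A)|}\Pr(A)\le \tfrac12 .
\]
Then with positive probability none of the events occurs.
\end{lemma}

\begin{proof}
Put $x_A=2^{|v(A)|}\Pr(A)$. The product of $1-x_B$ over the events $B$ that share a variable with $A$ is at least $2^{-|v(A)|}$. So \cite[Lemma 5.1.1]{AS} applies.
\end{proof}

\section{A tower of expanders}\label{s:tower}

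Put $\lambda_j=\lfloor \beta 2^j/6\rfloor$. Fix $j_0\geq 1$ with $\lambda_{j_0}\ge1$, and let $N=2^{j_0}$. The sequence $(\lambda_j)_{j\ge j_0}$ is strictly increasing, and $\lambda_j\ge\beta2^j/12$. For each $n\ge N$ choose a set-theoretic section $\sigma\colon Y_n\to Y_{n+1}$ of the reduction map.

\begin{definition}\label{def:Theta}
The graph $\Theta$ has one vertex $o$ in \emph{level} $N-1$, and the set $Y_n$ as its level $n$, for each $n\ge N$. Its edges are the following, each carrying a \emph{letter} from $\{a,b,c,s\}$:
\begin{enumerate}
\item an edge $y\to yu$ with letter $u$, for $y\in Y_n$ and $u\in\{a,b,c\}$;
\item an edge $y\to\sigma(y)s\in Y_{n+1}$ with letter $s$, for $y\in Y_n$;
\item an edge $o\to 1\in Y_N$ with letter $s$.
\end{enumerate}
\end{definition}

The labelling by letters is reduced. The vertex $o$ has valence one, so it lies on no cycle.

\begin{lemma}\label{lem:girth}
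A nontrivial reduced closed path in $\Theta$ that avoids $o$ and meets level $n$ has length at least $\beta n$.
\end{lemma}

\begin{proof}
Let $L$ be the length of the path and $m$ the lowest level that it meets, so $m\ge n-L$. Modulo $3^m$, each edge of the path acts as right multiplication by its letter. So the word of the path is the identity modulo $3^m$, and Lemma~\ref{lem:arith}(2) gives $L\ge2\beta(n-L)$. Since $2\beta\le1$, we get $L\ge\beta n$.
\end{proof}

We next replace each level by many copies of itself. Let $\mathbb V=\bigcup_j\F_2^{\,j}$, with the standard inclusions. Put $V_{N-1}=0$, and
\[
V_n=\F_2^{\,j}\qquad\text{for } 2^j\le n<2^{j+1},\quad j\geq j_0 .
\]
For $n\geq N$ we have $|V_n|\le|Y_n|$. So we can choose a map $\zeta\colon Y_n\to V_n$ that takes every value at least $|Y_n|/(2|V_n|)$ times.

\begin{definition}\label{def:E}
The graph $E$ has levels $E_{N-1}=\{(o,0)\}$ and $E_n=Y_n\times V_n$ for $n\ge N$. For each edge $y\to y'$ of $\Theta$ with letter $u$, and each vertex $(y,z)$ of $E$, there is an edge with letter $u$ from $(y,z)$ to
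\[
(y',z)\quad\text{if }u\neq c,\qquad\qquad (y',z+\zeta(y))\quad\text{if }u=c .
\]
We write $o$ also for $(o,0)$.
\end{definition}

The labelling of $E$ by letters is reduced, and the projection $E\to\Theta$ preserves letters. Hence, by Lemma~\ref{lem:girth}, a cycle of $E$ that meets level $n$ has length at least $\beta n$.

For a letter $u$, let $S_u$ be the partial isometry of $\ell^2(E)$ that moves basis vectors along the edges with letter $u$. If $u\ne s$ and $n\ge N$, it restricts to a unitary of $\ell^2(E_n)$.

\begin{lemma}\label{lem:gap}
There is $\eta'>0$ such that, for all $n\ge N$ and all $f\in\ell^2(E_n)$ with sum zero,
\[
\sum_{u\in\{a,b,c\}}\|f-S_uf\|^2\ge\eta'\|f\|^2 .
\]
In particular, $E$ is connected.
\end{lemma}

\begin{proof}
Write $f=f_0+f_1$, where $f_0(y,z)=\varphi(z)$ is the average of $f$ over $Y_n\times\{z\}$. Lemma~\ref{lem:arith}(1) gives
\[
\eta\|f_1\|^2\le\|f-S_af\|^2+\|f-S_bf\|^2 .
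\]
Since $\varphi$ has sum zero, the choice of $\zeta$ gives
\[
\|f_0-S_cf_0\|^2\ \ge\ \frac{|Y_n|}{2|V_n|}\sum_{z,z'\in V_n}|\varphi(z)-\varphi(z')|^2\ =\ \|f_0\|^2 .
\]
Thus $\|f_0\|\le\|f-S_cf\|+2\|f_1\|$, and the inequality follows. It implies that each level is connected, and consecutive levels are joined by edges.
\end{proof}

\section{A small cancellation labelling}\label{s:label}

For $j\ge j_0$, let $\Theta_j$ be the finite subgraph of $\Theta$ spanned by the levels in $[2^{j-1},2^{j+2})$. With $C=27^{48/\beta}$ we have
\begin{equation}\label{eq:size}
|\Theta_j|\le 27^{2^{j+2}}\le C^{\lambda_j},\qquad 2^j\le C^{\lambda_j}.
\end{equation}
A path of length $\lambda_j$ that starts at a level in $[2^j,2^{j+1})$ lies in $\Theta_j$. Cycles of $\Theta_j$ have length at least $\beta2^{j-1}>\lambda_j$, so a reduced path in $\Theta_j$ of length at most $\lambda_j$ has distinct vertices.

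The next lemma adapts the labelling argument of \cite{Osajda} to the connected graph $\Theta$.

\begin{lemma}\label{lem:colour}
There is a colouring $\kappa$ of the vertices of $\Theta$ by finitely many colours with the following property. If $\pi$ is a reduced path of length $\lambda_j$ in $\Theta_j$, then no other path in $\Theta$ has the same letters and the same sequence of colours as $\pi$.
\end{lemma}

\begin{proof}
It is enough to treat the indices $j$ in one residue class modulo $4$, and then take the product of the four colourings. The graphs $\Theta_j$ in one class are disjoint and are not joined by edges. We give a blank colour to the vertices outside them. Choose an integer $q$ so large that
\begin{equation}\label{eq:q}
\sum_{\lambda\ge1}(\lambda+1)(8C)^\lambda\,4^{\lambda+1}q^{-\lambda/2}\le\tfrac12 .
\end{equation}
We colour the graphs $\Theta_j$ of the class in increasing order, with $q$ non-blank colours. Suppose that the earlier ones have been coloured. Colour the vertices of $\Theta_j$ independently and uniformly, and consider the following events.
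\begin{enumerate}
\item For an earlier index $i$ of the class, and reduced paths $\pi$ in $\Theta_j$ and $\pi'$ in $\Theta_i$ of length $\lambda_i$ with the same letters, the event that $\pi$ and $\pi'$ have the same colours.
\item For distinct reduced paths $\pi,\pi'$ of length $\lambda_j$ in $\Theta_j$ with the same letters, the event that they have the same colours.
\end{enumerate}

An event of type (1) involves $\lambda_i+1$ variables and has probability $q^{-\lambda_i-1}$. An event of type (2) involves at most $2\lambda_j+2$ variables. To bound its probability, note that $\pi(k)\ne\pi'(k)$ for all $k$, since the labelling by letters is reduced. So the $\lambda_j+1$ pairs $\{\pi(k),\pi'(k)\}$ are the edges of a loopless multigraph of valence at most two. A spanning forest of this multigraph contains at least half of its edges. Hence the probability is at most $q^{-\lambda_j/2}$.

At most $(\lambda+1)8^\lambda$ paths of length $\lambda$ pass through a given vertex. Once one path of a pair is known, the other is determined by its initial vertex. By \eqref{eq:size}, for each $\lambda$ at most $(\lambda+1)(8C)^\lambda$ events with paths of length $\lambda$ involve a given variable. So \eqref{eq:q} and Lemma~\ref{lem:LLL} provide a colouring of $\Theta_j$ that avoids all the events.

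Now suppose that a path $\pi'\neq\pi$ has the same letters and colours as $\pi$. It has no blank vertex, so it lies in some $\Theta_i$ of the same class. The case $i=j$ is excluded by (2), and the case $i>j$ by (1) at stage $i$. If $i<j$, the initial segments of length $\lambda_i$ violate (1) at stage $j$.
\end{proof}

To distinguish the different lifts of a path to $E$, we use colours that depend linearly on the second coordinate.

\begin{lemma}\label{lem:code}
There are an integer $t$ and linear maps $\chi_y\colon\mathbb V\to\F_2^{\,t}$, indexed by the vertices $y$ of $\Theta$, with the following property. For every $j\geq j_0$, every reduced path $\pi$ of length $\lambda_j$ in $\Theta_j$, and every nonzero $z\in\F_2^{\,j}$, some vertex $y$ of $\pi$ has $\chi_y(z)\neq0$.
\end{lemma}

\begin{proof}
Choose the values of all the $\chi_y$ on the standard basis of $\mathbb V$ independently and uniformly. The vertices of $\pi$ are distinct, so a given pair $(\pi,z)$ fails with probability at most $2^{-t\lambda_j}$. By \eqref{eq:size}, there are at most $(8C^2)^{\lambda_j}$ such pairs for each $j$. The probability that some pair fails is therefore at most $\sum_{\lambda\ge1}(8C^22^{-t})^\lambda$, which is less than $1$ for large $t$.
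\end{proof}

\begin{definition}
The \emph{colour} of a vertex $(y,z)$ of $E$ is the pair $(\kappa(y),\chi_y(z))$. The \emph{label} of an edge of $E$ is the triple formed by its letter and the colours of its initial and terminal vertices. We denote the finite set of labels by $\mathcal S$.
\end{definition}

\begin{proposition}\label{prop:sc}
This labelling of $E$ satisfies $C'(1/6)$.
\end{proposition}

\begin{proof}
The labelling is reduced because the labelling by letters is. Let $\pi$ be a reduced path of length $\lambda_j$ that starts at a vertex $(y,z)$ whose level lies in $[2^j,2^{j+1})$. Let $\pi'$ be a path with the same labels. By Lemma~\ref{lem:colour}, the two paths have the same projection to $\Theta$. So $\pi'$ starts at a vertex $(y,z')$, and the second coordinates of $\pi$ and $\pi'$ differ by $z-z'\in\F_2^{\,j}$ at every step. Since the colours agree, $\chi_{y'}(z-z')=0$ for every vertex $y'$ of the projected path. Lemma~\ref{lem:code} gives $z=z'$, so $\pi=\pi'$.

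Thus a piece that starts at a level in $[2^j,2^{j+1})$ has length less than $\lambda_j$. A cycle containing it has length at least $\beta2^j\ge6\lambda_j$.
\end{proof}

\section{The subshift and its reduced crossed product}\label{s:K}

Let $\Lambda$ be the finitely generated group associated to $E$ in Theorem~\ref{thm:sc}, and write $|g|$ for word length with respect to $\mathcal S$. We identify the vertices of $E$ with elements of $\Lambda$, so that $o=1$ and an edge with label $e$ goes from some $g$ to $ge$. The word metric restricts to the path metric of $E$.

For $g\in E$, let $x(g)\subseteq\mathcal S\sqcup\mathcal S^{-1}$ be the set of words read by the paths of length one in $E$ that start at $g$. For $g\notin E$ put $x(g)=\emptyset$. Then $x$ is a point of the full shift over $\Lambda$ on a finite alphabet, with the action $(g\cdot x)(g')=x(g^{-1}g')$. Let $X$ be the closure of its orbit.

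We identify $f\in C(X)$ with the function $g\mapsto f(g^{-1}\cdot x)$ on $\Lambda$. Then $\Lambda$ acts on functions by right translation. The group $C(X,\Z)$ consists of the \emph{local} functions $f\colon \Lambda\to\Z$, meaning those for which there is $r$ such that $f(g)$ depends only on $(x(gw))_{|w|\le r}$. The vertex $o$ is the only vertex of $E$ without an edge with letter $a$. So its indicator function is local, and corresponds to a clopen set $U_0\subseteq X$.

Since the orbit of $x$ is dense, the regular representation at $x$ is faithful on $A=C(X)\rtimes_r\Lambda$. Thus $A$ is the $C^*$-algebra on $\ell^2(\Lambda)$ generated by the local functions and the right translations.

\begin{proposition}\label{prop:isometry}
There is an isometry $v\in C(X)\rtimes_r\Lambda$ with $1-vv^*=1_{U_0}$.
\end{proposition}

\begin{proof}
Extend the operators $S_u$ by zero to $\ell^2(\Lambda)$. Each $S_u$ belongs to $A$, because it is the sum, over the labels $e$ with letter $u$, of the operators $\delta_g\mapsto\delta_{ge}$ restricted to $\{g:e\in x(g)\}$. The projections $1_E$ and $Q=1_{E\setminus\{o\}}$ also belong to $A$. Put
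\[
\Delta=(1-1_E)+\sum_{u\in\{a,b,c\}}(Q-S_u)^*(Q-S_u)\in A .
\]
For $n\ge N-1$ let $\xi_n=|E_n|^{-1/2}1_{E_n}\in\ell^2(\Lambda)$. By Lemma~\ref{lem:gap}, the kernel of $\Delta$ is the closed span of the $\xi_n$, and $\Delta\ge\min\{1,\eta'\}$ on its orthogonal complement. So the projection $P$ onto this span belongs to $A$.

Every vertex of $E_n$ emits exactly one edge with letter $s$, and these edges end at distinct vertices of $E_{n+1}$. Hence $T=PS_sP$ satisfies
\[
T\xi_n=\Big(\frac{|E_n|}{|E_{n+1}|}\Big)^{1/2}\xi_{n+1}\qquad(n\geq N-1).
\]
For $n\ge N$ we have $|E_{n+1}|\le54|E_n|$, so these weights are bounded below. Therefore $T^*T$ is invertible in $PAP$, and $v_0=T(T^*T)^{-1/2}\in PAP$ satisfies $v_0\xi_n=\xi_{n+1}$. Then $v=v_0+(1-P)$ is an isometry, and $1-vv^*$ is the projection onto $\xi_{N-1}=\delta_o$.
\end{proof}

\section{The class in homology}\label{s:H}

\begin{proposition}\label{prop:H0}
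The class of $1_{U_0}$ has infinite order in $H_0(X\rtimes\Lambda)$.
\end{proposition}

\begin{proof}
Suppose that $m[1_{U_0}]=0$. Then there are local functions $f_e\colon\Lambda\to\Z$, for $e\in\mathcal S$, such that
\begin{equation}\label{eq:div}
m\,1_{\{o\}}(g)=\sum_{e\in\mathcal S}\big(f_e(g)-f_e(ge)\big)\qquad(g\in\Lambda).
\end{equation}
Choose $r$ such that each $f_e(g)$ depends only on $(x(gw))_{|w|\le r}$. After subtracting constants, we may assume that $f_e(g)=0$ whenever $d(g,E)>r$. Put $R=2r+4$.

We first write $m$ as a flux. Order the ball of radius $r+1$ in $\Lambda$, starting with the identity. If $d(g,E)\le r+1$, put $\rho(g)=gw$, where $w$ is the first element of the ball with $gw\in E$. Take $j\geq j_0$ with $2^{j-1}>2R$, and put $n=3\cdot2^{j-1}$. Every level within $2R$ of $n$ then lies in $[2^j,2^{j+1})$. The set
\[
W=\{g\in\Lambda: d(g,E)\le r+1\text{ and $\rho(g)$ has level at most $n$}\}
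\]
is finite and contains $o$. Summing \eqref{eq:div} over $W$, we obtain
\begin{equation}\label{eq:flux}
m=\sum_{p\in E}\Phi(p),\qquad
\Phi(p)=\sum_{e\in\mathcal S}\ \sum_{\rho(g)=p}f_e(g)\big(1_W(g)-1_W(ge^{-1})\big).
\end{equation}
In a nonzero term we have $d(g,E)\le r$, so $\rho(ge^{-1})$ is defined. Its distance from $p$ is at most $2r+3$ in $\Lambda$, and hence in $E$. The levels of these two vertices lie on opposite sides of $n+\frac12$. So $\Phi(p)=0$ unless the level of $p$ is within $R$ of $n$.

Let $\mathcal L(p)$ be the set of label words of the paths of length at most $R$ in $E$ that start at $p$. We claim that, with $n$ fixed, $\Phi(p)$ depends only on $\mathcal L(p)$ and the level of $p$. Indeed, the formula for $\Phi(p)$ only involves the values $x(pw)$ for $|w|\le2r+3$, and the levels of those points $pw$ that lie in $E$. Since $E$ is isometrically embedded, such a point $pw$ lies in $E$ if and only if $w$ is represented by a word in $\mathcal L(p)$ of length at most $2r+3$. In that case $x(pw)$ is given by the one-symbol extensions of this word in $\mathcal L(p)$. The difference between the levels of $pw$ and $p$ is the exponent sum of the letter $s$ in the word. This proves the claim.

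Now let $y$ be a vertex of $\Theta$ whose level is within $R$ of $n$, and put
\[
H_y=\{z\in\F_2^{\,j}:\chi_{y'}(z)=0\text{ for all $y'$ with }d_\Theta(y,y')\le R\}.
\]
A ball of radius $R$ in $\Theta$ has at most $8^{R+1}$ vertices, so $\dim H_y\ge j-t\,8^{R+1}$. On the levels in $[2^j,2^{j+1})$, the group $\F_2^{\,j}$ acts by translating the second coordinate, and this action preserves edges and letters. An element of $H_y$ also preserves the colours of all vertices within distance $R$ of $(y,z)$. Hence $\mathcal L(y,z)$, and with it $\Phi(y,z)$, is constant as $z$ runs through a coset of $H_y$. It follows that $\sum_z\Phi(y,z)$ is divisible by $|H_y|$.

By \eqref{eq:flux}, $m$ is divisible by $2^{\,j-t8^{R+1}}$ for all large $j$. Since $t$ and $R$ do not depend on $j$, we conclude that $m=0$.
\end{proof}

\section{Free minimal actions}\label{s:minimal}

Call a charge on a Cantor set \emph{rich} if every nonempty clopen set has nonempty proper clopen subsets of every rational charge.

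\begin{lemma}\label{lem:rich}
For every $q\in\Q$ there is a rich charge of total mass $q$ on the Cantor set. Every rich charge is preserved by some minimal homeomorphism.
\end{lemma}

\begin{proof}
Consider the simple dimension group $\Q^2$ with positive cone $\{(\alpha,\alpha'):\alpha>0\}\cup\{0\}$ and order unit $(1,0)$. By \cite{HPS}, it is the ordered group of coinvariants of a minimal homeomorphism of the Cantor set. Passing to a sufficiently fine Kakutani--Rokhlin partition shows that each element strictly between $0$ and $[1_B]$ is the class of a nonempty proper clopen subset of $B$. So the homomorphism $(\alpha,\alpha')\mapsto q\alpha+\alpha'$ defines an invariant rich charge of total mass $q$.

Any two rich charges with the same total mass are related by a homeomorphism. Indeed, suppose that two finite clopen partitions have been matched so as to preserve charges. If an atom on one side is split in two, richness gives a matching splitting on the other side. A back-and-forth argument now produces the homeomorphism, and the second assertion follows.
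\end{proof}

\begin{proposition}\label{prop:minimal}
Let a countable torsion-free group $\Lambda$ act on a compact metrizable zero-dimensional space $X$. Let $U_0\subseteq X$ be a clopen set whose class has infinite order in $H_0(X\rtimes\Lambda)$. Then there are a free minimal action of $\Gamma=\Lambda*\Z$ on the Cantor set $\Omega$, and a continuous $\Lambda$-equivariant map $\pi\colon\Omega\to X$, such that the class of $\pi^{-1}(U_0)$ has infinite order in $H_0(\Omega\rtimes\Gamma)$.
\end{proposition}

\begin{proof}
Start with an invariant charge on $X$ that is nonzero on $U_0$. We replace $X$ three times by a space mapping to it, each time keeping an invariant charge that is nonzero on the preimage of $U_0$.

\emph{Step 1: making the action of $\Lambda$ free} (compare \cite{HM}). For $g\ne1$ let
\[
F_g=\{\omega\colon\Lambda\to\Z/2\ :\ \omega(gg')=\omega(g')+1\text{ for all }g'\in\Lambda\},
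\]
with $\Lambda$ acting by right translation. Since $g$ has infinite order, $F_g$ is a coset of a closed subgroup of $(\Z/2)^\Lambda$. Haar measure gives it an invariant charge of total mass $1$. The element $g$ has no fixed point in $F_g$. So $\Lambda$ acts freely on $X\times\prod_{g\neq1}F_g$, and preserves the product charge.

Remove from this space the union of all clopen sets on whose clopen subsets the charge vanishes identically. By compactness, the charge descends to the remaining closed invariant set $X_1$. Every nonempty clopen subset of $X_1$ has a clopen subset of nonzero charge.

\emph{Step 2: making the action minimal.} Let $D$ be a Cantor set with trivial $\Lambda$-action and a rich charge of total mass $1$. The product charge $\nu$ on the Cantor set $X_2=X_1\times D$ is rich, since every nonempty clopen set contains a rectangle whose first factor has nonzero charge. By Lemma~\ref{lem:rich}, some minimal homeomorphism $T$ of $X_2$ preserves $\nu$. Letting the generator $\tau$ of $\Z$ act as $T$, we obtain a minimal action of $\Gamma$ on $X_2$ that preserves $\nu$. Its restriction to $\Lambda$ is free.

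\emph{Step 3: making the action of $\Gamma$ free.} Let $K$ be the inverse limit, over the finite clopen partitions $\mathcal P$ of $X_2$, of the profinite completions of the free groups on $\mathcal P$. This is a metrizable profinite group, with a canonical continuous map $\iota\colon X_2\to K$. Since free groups are residually finite, a nonempty reduced word in the points of $X_2$ has nontrivial value in $K$. Let $\Gamma$ act on $X_2\times K$ by
\[
g(z,k)=(gz,k)\quad(g\in\Lambda),\qquad \tau(z,k)=(Tz,\iota(z)k).
\]
An element of $\Gamma\setminus\Lambda$ can be written as $g_n\tau^{\varepsilon_n}\cdots g_1\tau^{\varepsilon_1}g_0$, with $n\geq1$, $\varepsilon_i=\pm1$ and $g_i\in\Lambda$, where $g_i\ne1$ whenever $\varepsilon_{i+1}=-\varepsilon_i$. Applied to $(z,k)$, it multiplies $k$ on the left by a word $\iota(z_n)^{\varepsilon_n}\cdots\iota(z_1)^{\varepsilon_1}$. If $\varepsilon_{i+1}=-\varepsilon_i$, then $z_{i+1}$ is either $g_iz_i$ or $T^{-1}g_iTz_i$, and so differs from $z_i$. Thus the word is reduced, and it follows that $\Gamma$ acts freely on $X_2\times K$.

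Let $\Omega\subseteq X_2\times K$ be a minimal closed invariant subset. It is a Cantor set, and it maps onto $X_2$. Right translation by $K$ commutes with $\Gamma$, so each right translate of $\Omega$ either equals $\Omega$ or is disjoint from it. Hence the fibres of $\Omega\to X_2$ are the orbits of the closed subgroup $H=\{k\in K:\Omega k=\Omega\}$. A locally constant function on $\Omega$ is invariant under an open subgroup of $H$. Averaging over $H$ therefore takes locally constant rational functions on $\Omega$ to locally constant rational functions on $X_2=\Omega/H$. This map is $\Gamma$-equivariant and is left inverse to the pullback. Composing it with $\nu$ gives the required invariant charge on $\Omega$.
\end{proof}

We can now prove our main result.

\begin{theorem}\label{thm:main}
There are a finitely generated torsion-free group $\Gamma$ of cohomological dimension at most $2$, a free minimal action of $\Gamma$ on the Cantor set $\Omega$, and a clopen set $U\subseteq\Omega$, such that the groupoid $\G=\Omega\rtimes\Gamma$ has the following properties.
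\begin{enumerate}
\item The projections $1$ and $1_{\Omega\setminus U}$ are Murray--von Neumann equivalent in $C^*_r(\G)$.
\item The class $[1_U]$ has infinite order in $H_0(\G)$.
\end{enumerate}
Consequently $\Typ(\G)\to\mathcal V(C^*_r(\G))$ is not injective, and the kernel of $\mu_0\colon H_0(\G)\to K_0(C^*_r(\G))$ contains an element of infinite order.
\end{theorem}

\begin{proof}
Apply Proposition~\ref{prop:minimal} to the subshift $X$ of Section~\ref{s:K}, using Proposition~\ref{prop:H0}, and put $U=\pi^{-1}(U_0)$. This gives (2). The group $\Gamma=\Lambda*\Z$ has the stated properties by Theorem~\ref{thm:sc}(1). The map $\pi$ induces a unital $*$-homomorphism
\[
C(X)\rtimes_r\Lambda\longrightarrow C(\Omega)\rtimes_r\Lambda\subseteq C(\Omega)\rtimes_r\Gamma
\]
that takes $1_{U_0}$ to $1_U$. So (1) follows from Proposition~\ref{prop:isometry}.

By (1), the elements $[\Omega]$ and $[\Omega\setminus U]$ of $\Typ(\G)$ have the same image in $\mathcal V(C^*_r(\G))$, and $\mu_0([1_U])=0$. By (2), these two elements are distinct.
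\end{proof}

\begin{corollary}
There is a minimal principal Hausdorff ample groupoid with Cantor unit space whose unit class has infinite order in $H_0$ and is zero in $K_0$ of the reduced $C^*$-algebra.
\end{corollary}

\begin{proof}
Take the reduction $\G|_U$. An invariant charge that is nonzero on $U$ restricts to it. By minimality, its reduced $C^*$-algebra is a full corner of $C^*_r(\G)$, and so has the same $K_0$-group.
\end{proof}

\section{Assembly maps}\label{s:assembly}

\subsection{The Baum--Connes map with coefficients}
Let $\Gamma$ be a countable group and $A$ a separable $\Gamma$-$C^*$-algebra, and consider the assembly map $K_*^{\mathrm{top}}(\Gamma;A)\to K_*(A\rtimes_r\Gamma)$ of \cite{BCH}. If $\Gamma$ is torsion-free, filtering $E\Gamma$ by skeleta gives a spectral sequence
\[
E^2_{p,q}=H_p(\Gamma;K_q(A))\ \Longrightarrow\ K^{\mathrm{top}}_{p+q}(\Gamma;A).
\]
The edge map $H_0(\Gamma;K_0(A))\to K_0^{\mathrm{top}}(\Gamma;A)$, followed by assembly, is the map induced by the inclusion of $A$ in $A\rtimes_r\Gamma$; see \cite[Section 6]{Kasparov} and \cite{PY}. If $\Gamma$ has a $\gamma$-element, that is, a dual Dirac morphism, then the assembly map is split injective for every $A$ \cite[Section 8]{MN}.

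\begin{theorem}\label{thm:BC}
For the action in Theorem~\ref{thm:main}, the kernel of the assembly map
\[
K_0^{\mathrm{top}}(\Gamma;C(\Omega))\longrightarrow K_0(C(\Omega)\rtimes_r\Gamma)
\]
contains an element of infinite order. In particular, $\Gamma$ has no $\gamma$-element.
\end{theorem}

\begin{proof}
We have $K_0(C(\Omega))=C(\Omega,\Z)$ and $K_1(C(\Omega))=0$. So $E^2_{0,0}=H_0(\G)$, and $E^2_{p,q}=0$ if $q$ is odd or $p\ge3$. The differentials ending at $E^r_{0,0}$ start at $E^r_{r,1-r}$, which is zero for all $r\ge2$. Thus the edge map is injective. The image of $[1_U]$ under it has infinite order, and assembly takes this element to $\mu_0([1_U])=0$.
\end{proof}

\subsection{The coarse assembly map}
Let $\Xi$ be a connected graph of bounded valence, with the path metric on its vertices. Fix a separable infinite-dimensional Hilbert space $\mathcal H$. The \emph{Roe algebra} $C^*(\Xi)$ is the norm closure of the bounded operators on $\ell^2(\Xi)\otimes\mathcal H$ that have finite propagation and compact matrix entries. The simplices of the \emph{Rips complex} $P_R(\Xi)$ are the sets of vertices of diameter at most $R$. The coarse assembly map
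\[
\mu_\Xi\colon\varinjlim_R K_*(P_R(\Xi))\longrightarrow K_*(C^*(\Xi))
\]
is defined on locally finite $K$-homology, and is natural for inclusions of subspaces \cite{Roe, WYbook}. The coarse Novikov conjecture asserts that it is injective for every space of bounded geometry.

Our example uses only the graph $\Theta$ and the fifth generator $h$. Let $\Xi$ consist of the copies $\{i\}\times\Theta$ of $\Theta$, for $i\in\Z$, together with edges with letter $h$
\[
(i,y)\to(i+1,yh)\quad(y\in Y_n,\ n\geq N),\qquad (i,o)\to(i+1,o).
\]
This graph is connected and has valence at most $10$. The \emph{level} of $(i,y)$ is the level of $y$. The bottom level $\Z\times\{o\}$ is an isometrically embedded line. The fundamental class of $\R=P_1(\Z)$ therefore defines an element $\alpha\in\varinjlim_RK_1(P_R(\Xi))$.

\begin{theorem}\label{thm:coarse}
The element $\alpha$ has infinite order, and $\mu_\Xi(\alpha)=0$. In particular, the coarse Novikov conjecture is false, even rationally.
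\end{theorem}

\begin{proof}
We first show that $\alpha$ has infinite order. Fix $R\ge1$. The labelling of $\Xi$ by letters is reduced, and the proof of Lemma~\ref{lem:girth} applies to the cycles of $\Xi$ that avoid the bottom level. So we can choose $n$ so large that no cycle of length at most $3R$ meets level $n$. Let $\psi$ be the $1$-cochain that takes the value $1$ on the edges from $\{0\}\times\Theta$ to $\{1\}\times\Theta$ in levels at most $n$, and the value $0$ on all other edges. It has finite support.

A cycle of length at most $3R$ lies entirely above or entirely below level $n$. Above that level $\psi$ vanishes, and below it $\psi$ is the coboundary of the indicator function of $\{(i,y): i\ge1\}$. Hence $\psi$ sums to zero along every closed path of length at most $3R$. Summing $\psi$ along paths of length at most $R$ therefore extends it to a finitely supported simplicial cocycle on $P_R(\Xi)$. The formula
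\[
\sum_k t_kp_k\longmapsto\exp\Big(2\pi\sqrt{-1}\,\sum_kt_k\psi(p_0,p_k)\Big),
\]
on a simplex with vertices $p_0,p_1,\dots$, defines a continuous map from $P_R(\Xi)$ to the circle. This map equals $1$ outside a compact set, and has winding number one along the bottom line. Its class in $K_1(C_0(P_R(\Xi)))$ pairs to $\pm1$ with the image of the fundamental class of $\R$. So that image has infinite order for every $R$, and hence so does $\alpha$.

We now show that $\mu_\Xi(\alpha)=0$. Let $\Pi=\Z\times\{n\in\Z:n\ge N-1\}$ be a discrete half-plane, with horizontal shift $T_1$ and vertical shift $T_2$ on $\ell^2(\Pi)$. Let $J\colon\ell^2(\Pi)\to\ell^2(\Xi)$ be the isometry that takes $\delta_{(i,n)}$ to the normalized indicator function of level $n$ of $\{i\}\times\Theta$. We claim that conjugation by $J\otimes1$ maps $C^*(\Pi)$ into $C^*(\Xi)$.

Let $\mathcal B$ be the norm closure of the finite propagation operators on $\ell^2(\Xi)$. Then $\mathcal B\otimes1$ multiplies $C^*(\Xi)$ into itself. Define $S_u\in\mathcal B$ for each letter $u$ as before. By Lemma~\ref{lem:arith}(1), $P=JJ^*$ is the spectral projection at an isolated point of the spectrum of the Laplacian for the letters $a,b$. So $P\in\mathcal B$. We have $JT_1J^*=S_hP\in\mathcal B$. As in Proposition~\ref{prop:isometry}, $PS_sP$ is a weighted vertical shift on the range of $J$, with weights bounded below. Its polar part is $JT_2J^*$, which therefore belongs to $\mathcal B$.

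Next let $D=(D_{(i,n)})$ be a bounded diagonal operator on $\ell^2(\Pi)\otimes\mathcal H$ with compact entries. Let $\widetilde D\in C^*(\Xi)$ be the diagonal operator with entry $D_{(i,n)}$ at every vertex of level $n$ of $\{i\}\times\Theta$. Then
\[
(J\otimes1)D(J\otimes1)^*=(P\otimes1)\widetilde D\in C^*(\Xi).
\]
The products of such operators $D$ with powers of $T_1$, $T_2$ and their adjoints span a dense subspace of $C^*(\Pi)$. This proves the claim.

On the boundary line of $\Pi$, the isometry $J$ is the inclusion of the bottom line of $\Xi$. So the map $C^*(\Z)\to C^*(\Xi)$ induced by that line factors through $C^*(\Pi)$. But $K_*(C^*(\Pi))=0$, by the Eilenberg swindle for half-spaces \cite[Chapter 9]{Roe}. By naturality of assembly, $\mu_\Xi(\alpha)=0$.
\end{proof}

\begin{remark}
Our arguments use spectral gaps in the regular representation, and say nothing about maximal crossed products or maximal Roe algebras. They do not give a counterexample to the Baum--Connes conjecture without coefficients, or to the classical Novikov conjecture. The action in Theorem~\ref{thm:main} has no invariant probability measure, since its crossed product is simple and contains a proper isometry. It would be interesting to know whether $\mu_0$ can also kill an element of infinite order for a free minimal action that preserves a probability measure.
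\end{remark}

\end{document}
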